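\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\G{{\bf G}}
\def\A{{\cal A}}
\def\O{{\cal O}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\dist{\mathrm{dist}}
\def\proof{\noindent{\bf Proof.} }
\def\endproof{\hfill$\square$\medskip}

\begin{document}
\title{\bf Large time behavior of entropy solutions to scalar balance laws with singular nonlocal sources}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the behavior as $t\to\infty$ of entropy solutions, with arbitrary $L^2$ data, to convex scalar balance laws whose source is an odd singular integral. In the periodic case, every solution obeys a bound independent of its data, its shocks die out, and it converges uniformly to a compact set of reversible solutions. These are log-Lipschitz continuous, which is optimal, and the limit is in general not constant. For the Burgers--Hilbert equation on the line we find a monotonicity formula. It shows that every solution decays in time average, uniformly in the region $x\le o(t)$, although the linearized equation has neither damping nor dispersion. There are no solitary waves and no time periodic solutions in $L^2(\R)$.
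\medskip

\noindent{\bf AMS Mathematics Subject Classification.} 35B40, 35B65, 35L65, 76B15.
\end{abstract}

\section{Introduction}

Let $\Omega$ be the line $\R$ or the circle $\T=\R/2\pi\mathbb Z$. This paper concerns the balance law
\begin{equation}\label{BL}
u_t+f(u)_x=\G[u],\qquad u(0,\cdot)=\bar u\in L^2(\Omega),
\end{equation}
whose source is the singular integral
\[
\G[g](x)=\mathrm{p.v.}\int_\R K(x-y)\,g(y)\,dy .
\]
Two assumptions are made throughout.
\begin{itemize}
\item[\bf(H1)] $f\in C^4(\R)$, and $\kappa\le f''\le 1/\kappa$ for some $\kappa>0$.
\item[\bf(H2)] $K\in C^2(\R\setminus\{0\})$ is odd, and $|K^{(i)}(x)|\le C_K|x|^{-1-i}$ for $i=0,1,2$.
\end{itemize}
These are the odd kernels in the class of \cite{BFNS}. By {\bf(H2)}, $\G$ is a Fourier multiplier with a bounded, odd, imaginary symbol $\widehat K$ (see \cite{S}). On $\T$ it acts through the values $\widehat K(n)$, with $\widehat K(0)=0$. Thus $\G$ is bounded and skew-adjoint on $L^2(\Omega)$. In general it is unbounded on $L^1$ and on $L^\infty$, and (\ref{BL}) has no comparison principle.

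The model case $f(u)=u^2/2$, $K(x)=1/(\pi x)$ is the Burgers--Hilbert equation
\begin{equation}\label{BH}
u_t+(u^2/2)_x=Hu ,
\end{equation}
proposed by Biello and Hunter \cite{BiH} for waves on a vorticity front. Since $H^2=-I$, all linear waves oscillate with frequency one and have zero group velocity. Small smooth solutions have a cubic lifespan \cite{HI,HITW}, while large gradients lead to breaking \cite{CCG,SW,Y}. The local structure of shocks was analyzed in \cite{BZ,BGGN,BFNS}. Global entropy solutions on the line were constructed in \cite{BN}, and in \cite{FN} for general $f$ and $K$. Their uniqueness for (\ref{BH}) was recently proved in \cite{DN}. Periodic traveling waves were found in \cite{H}, and a highest wave with a cusp in \cite{DG}. Smooth perturbations of small waves are controlled on long finite time intervals \cite{CCZ}, and one large wave is known to be linearly unstable \cite{CGP}.

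To our knowledge, none of these works tells what a general solution does after its shocks have formed, as $t\to\infty$. If $\G=0$, every periodic solution tends to its mean like $1/t$. For (\ref{BH}) this fails, because of the traveling waves. On the line it is not clear that anything should decay, since the linear flow is periodic in time. Our aim is to address both situations, with no restriction on the size or the regularity of the data.

\begin{definition}\label{def}
Let $I\subseteq\R$ be an interval. A function $u\in C(I;L^2(\Omega))$ is an {\bf entropy solution} if
\begin{equation}\label{ent}
\eta(u)_t+q(u)_x\le\eta'(u)\,\G[u]
\end{equation}
in distributions, for every convex $\eta\in C^2(\R)$ with $\eta''$ compactly supported and $q'=\eta'f'$. It is a {\bf reversible solution} if $I=\R$ and equality holds in (\ref{ent}) for all such $\eta$.
\end{definition}

The first notion is equivalent to the one in \cite{BN,FN}, which uses Kru\v zkov's entropies. Since $K$ is odd, if $u$ is reversible then so is $u(-t,-x)$.

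Section 2 states the results and outlines the arguments. Section 3 contains the estimates shared by all entropy solutions. The periodic case is treated in Section 4 and the line in Section 5. The estimates on the singular integrals are collected in the Appendix.

\section{Main results}

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$ and $\|\cdot\|=\|\cdot\|_2$. The positive constants $C,c_0$, and those implied by $\O(\cdot)$, depend only on $\kappa$ and $C_K$. On $\T$ the mean $m$ of a solution is conserved. Replacing $u$ by $u-m$ and $f$ by $f(m+\cdot)$, {\it we assume that all periodic solutions have zero mean}. Define
\[
\A\doteq\big\{U(0,\cdot):\ U\text{ is a reversible solution on }\R\times\T\big\}.
\]

\begin{theorem}\label{t1}
Assume {\bf(H1)}--{\bf(H2)} and let $\Omega=\T$. The set $\A$ is compact in $C(\T)$, and every $g\in\A$ satisfies
\begin{equation}\label{LL}
\|g\|_\infty\le C,\qquad |g(x+h)-g(x)|\le C\,h\ln\frac2h\qquad(0<h\le1).
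\end{equation}
Every entropy solution $u$ on $[0,\infty[$ has the following properties.
\begin{itemize}
\item[(i)] $\|u(t)\|_\infty\le C(1+1/t)$ for all $t>0$.
\item[(ii)] $\dist_{L^\infty}(u(t),\A)\to0$ as $t\to\infty$. In particular, the largest jump of $u(t)$ tends to zero. Every sequence $t_n\to\infty$ has a subsequence along which $u(t_n+\cdot,\cdot)$ converges, in $L^\infty([-T,T]\times\T)$ for all $T$, to a reversible solution.
\item[(iii)] For each $\ve>0$, the measure of $\{t>0:\dist_{L^\infty}(u(t),\A)>\ve\}$ is bounded independently of $u$.
\end{itemize}
\end{theorem}

The next result bounds the size of the limit from both sides. Let ${\bf B}$ be the multiplier with the real symbol $i\widehat K(\xi)/\xi$, so that $\G=-\partial_x{\bf B}$, and set $N(g)\doteq\frac12\langle g,{\bf B}g\rangle$. For (\ref{BH}) one has $N(g)=\frac12\|g\|^2_{\dot H^{-1/2}}$.

\begin{theorem}\label{t2}
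Under the assumptions of Theorem \ref{t1}, every entropy solution satisfies
\begin{equation}\label{action}
\sup_{t\ge0}\big|N(u(t))-N(\bar u)\big|\le C\|\bar u\|^{8/3},\qquad
\lim_{t\to\infty}\|u(t)\|^2\ge c_0|N(\bar u)|-C\|\bar u\|^{8/3}.
\end{equation}
For the Burgers--Hilbert equation one also has
\begin{equation}\label{43}
\lim_{t\to\infty}\frac1{2\pi}\int_\T u^2(t,x)\,dx\le\frac43 .
\end{equation}
\end{theorem}

For (\ref{BH}), the solution with data $\ve g$ therefore does not decay, for any $g\neq0$ and all small $\ve\ne0$, however rough $g$ is. On the other hand, no periodic solution with variance larger than $4/3$ stays smooth for all positive times.

On the line the behavior is different. Equation (\ref{BH}) is invariant under $u\mapsto\lambda^{-1}u(t,\lambda x)$, so the normalization $\|\bar u\|\le1$ below is not a smallness condition.

\begin{theorem}\label{t3}
Let $u$ be an entropy solution of (\ref{BH}) on $[0,\infty[\,\times\R$, with $\|\bar u\|\le1$.
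\begin{itemize}
\item[(i)] For all $x_0\in\R$ and $R,T\ge1$,
\begin{equation}\label{Mor}
\int_1^T\!\!\int_{x_0-R}^{x_0+R}u^6\,dx\,dt\le C\,\big(R+T^{2/3}\big).
\end{equation}
\item[(ii)] If $r(t)/t^{2/3}\to\infty$, then $\int_{-\infty}^{-r(t)}u^2(t,x)\,dx\to0$ as $t\to\infty$.
\item[(iii)] If $r(t)=o(t)$ is measurable, then
\[
\lim_{T\to\infty}\frac1T\int_1^T\|u(t)\|_{L^\infty(]-\infty,\,r(t)])}\,dt=0 .
\]
\item[(iv)] If $u$ is periodic in time, or $u(t,x)=\vp(x-ct)$ for some $c\in\R$, then $u\equiv0$.
\end{itemize}
\end{theorem}

\begin{remark}
The modulus in (\ref{LL}) cannot be improved. The highest wave of \cite{DG} is a continuous traveling wave, hence reversible by the chain rule, and it has a cusp of the form $\frac1\pi|x|\ln|x|$.
\end{remark}

\begin{remark}
Some questions remain open. We do not classify the reversible solutions. On the line we do not prove decay in the region where $x/t$ is bounded away from zero and positive. Theorem \ref{t3} excludes traveling waves there, but not unsteady pulses moving to the right. We also do not know whether the time average in (iii) can be removed.
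\end{remark}

\subsection{Normalization and second differences}
After passing to a moving frame, we may assume $f(0)=f'(0)=0$. We always write $v\doteq\G[u]$, and for $h\ge0$ we set
\[
D_hg(x)\doteq\int_0^h\big[g(x+s)-g(x-s)\big]\,ds .
\]
This is the second difference of a primitive of $g$. We shall bound $D_hu$ from above in terms of $D_hv$. The argument is the one used for semiconcavity of solutions to Hamilton--Jacobi equations \cite{CS}. One-sided H\"older bounds for less singular sources were obtained by a different method in \cite{MX}.

\subsection{Structure of the periodic limit}
The one-sided bound gives compactness. As in LaSalle's invariance principle, the limits as $t\to\infty$ dissipate nothing, so they are reversible and the bound becomes two-sided. For bounded sources, two-sided H\"older estimates on continuous solutions go back to Dafermos \cite{D}. Here the source is as regular as the solution, up to a logarithm, and the estimate improves itself until it reaches (\ref{LL}).

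\subsection{A monotone functional}
Theorem \ref{t3} and the bound (\ref{43}) come from the following identity for (\ref{BH}), which holds formally for smooth decaying solutions:
\begin{equation}\label{formal}
\frac d{dt}\int_\R\Big(x\,\frac{u^2+v^2}2+2u^2v\Big)dx=\frac1{6\pi}\iint\frac{(u(x)-u(y))^4}{(x-y)^2}\,dx\,dy .
\end{equation}
The first term alone has derivative $\frac23\int u^3$, which has no sign. The cubic term is a normal form correction in the spirit of \cite{HI,HITW}. The point is that the resulting quartic term is exactly positive, at any amplitude.

The fourth power arises as in Tartar's compensated compactness argument \cite{T} and in the K\'arm\'an--Howarth--Monin identity of \cite{GJO}. A positive quadratic term of the same type, along a single characteristic, was used in \cite{CCG} to prove blow-up. Deducing local decay from a localized virial identity is a standard strategy for dispersive equations, see \cite{MP,AIT}. In those works the positive term comes from the linear group velocity, which vanishes here.

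At a shock the right side of (\ref{formal}) is infinite. Lemma \ref{mono} is a truncated and localized version, valid for all entropy solutions.

\section{Key estimates on entropy solutions}

In this section $\Omega$ is $\R$ or $\T$. In both cases
\begin{equation}\label{CS}
\Big|\int_x^{x+h}g\Big|\le\sqrt h\,\|g\|\qquad\text{for all }h>0,
\end{equation}
provided that $g$ has zero mean when $\Omega=\T$.

\begin{lemma}\label{semi}
If $u$ is an entropy solution on $[t-\tau,t]$, then for all $x$ and $h>0$
\begin{equation}\label{key}
D_hu(t,x)\le\frac{h^2}{\kappa\tau}+\tau\cdot\sup\big\{D_kv(s,y):\ s\in[t-\tau,t],\ 0\le k\le h,\ y\in\Omega\big\}.
\end{equation}
\end{lemma}

\proof {\bf 1.} Suppose first that $v$ is a given smooth function with compact support, and that $u$ is the bounded classical solution of $u_t+f(u)_x=v+\ve u_{xx}$ with data in $C_c^\infty$ at time $t-\tau$. Set
\[
k(s)=\frac h\tau(s-t+\tau),\qquad \Theta(s,x)=D_{k(s)}u(s,x),\qquad u_\pm=u(s,x\pm k(s)).
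\]
Then $\Theta(t-\tau,\cdot)=0$, $\Theta_x=u_++u_--2u$, and
\[
\Theta_s-\ve\Theta_{xx}=\frac h\tau(u_+-u_-)-\big[f(u_+)+f(u_-)-2f(u)\big]+D_kv .
\]
By {\bf(H1)}, the bracket is at least
\[
\frac\kappa4(u_+-u_-)^2+2f\Big(\frac{u_++u_-}2\Big)-2f(u)=\frac\kappa4(u_+-u_-)^2+b\,\Theta_x ,
\]
where $b$ is a bounded difference quotient of $f$. Hence $\Theta_s+b\Theta_x-\ve\Theta_{xx}\le h^2/(\kappa\tau^2)+D_kv$, and the maximum principle gives (\ref{key}). Letting $\ve\to0$, the same bound holds for the Kru\v zkov solution with source $v$.
\medskip

{\bf 2.} Now let $u$ be as in the statement. Choose smooth compactly supported $v_n\to v$ in $C([t-\tau,t];L^2)$ and $\bar u_n\to u(t-\tau)$ in $L^2$. Let $u_n$ be the corresponding Kru\v zkov solutions. They are bounded in $L^2$, uniformly in $n$. Since $u_n$ is bounded and $u,f(u),v$ are locally integrable, the doubling of variables \cite{K} gives
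\[
|u-u_n|_t+\big(\mathrm{sign}(u-u_n)(f(u)-f(u_n))\big)_x\le|v-v_n| .
\]
On $\T$ we integrate this inequality. On $\R$ we test it with a cut-off function at scale $R$. The flux is bounded by $C(u^2+u_n^2)$, so it contributes at most a constant times $1/R$. Letting $n\to\infty$ and then $R\to\infty$, we find $u_n(t)\to u(t)$ in $L^1_{loc}$. Both sides of (\ref{key}) pass to the limit. \endproof

Denote the one-sided averages of $g$ by
\[
m_h^+g(x)=\frac1h\int_x^{x+h}g,\qquad m_h^-g(x)=\frac1h\int_{x-h}^xg .
\]
One has $m^\pm_{2h}g(x)-m_h^\pm g(x)=\pm D_hg(x\pm h)/(2h)$. Summing over $h_j=2^{-j}h$ gives, at every Lebesgue point,
\begin{equation}\label{dyad}
\pm\big(m_h^\pm g(x)-g(x)\big)=\sum_{j\ge1}\frac{D_{h_j}g(x\pm h_j)}{2h_j}.
\end{equation}

\begin{lemma}\label{ole}
Let $u$ be an entropy solution on $[t-\tau,t]$, with $\|u(s)\|\le L$ on this interval. Set $\omega(h)\doteq C(h/\tau+L^{1/2}h^{1/4})$, with $C$ large enough. Then $g=u(t)$ satisfies, for all $h>0$ and a.e.\ $x$,
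\begin{gather}
m_h^+g(x)-\omega(h)\le g(x)\le m_h^-g(x)+\omega(h),\qquad g(x+h)-g(x)\le2\omega(h),\label{one}\\
\|g\|_\infty\le CL^{2/3}(1+\tau^{-1/3}),\qquad \|g(\cdot+h)-g\|_3^3\le48L^2\omega(h).\label{inf}
\end{gather}
If $\Omega=\T$, then also $\|g\|_\infty\le C(\tau^{-1}+L^{1/2})$.
\end{lemma}

\proof By (\ref{CS}), $|D_kv|\le CL\sqrt k$. Lemma \ref{semi}, with $\tau$ replaced by $\min\{\tau,h^{3/4}L^{-1/2}\}$, gives
\[
D_hg\le C\big(h^2/\tau+L^{1/2}h^{5/4}\big).
\]
The first part of (\ref{one}) now follows from (\ref{dyad}). The second part follows from the first, because $m_h^-g(x+h)=m_h^+g(x)$.

By (\ref{one}) and (\ref{CS}), $\|g\|_\infty\le Lh^{-1/2}+\omega(h)$. The choice $h=(L\min\{1,\tau\})^{2/3}$ gives the first bound in (\ref{inf}). On $\T$ one may instead take $h=2\pi$, for which $m_h^\pm g=0$.

Finally, write $g_h=g(\cdot+h)$. We have $\int(g_h^3-g^3)=0$ and
\[
\tfrac14(g_h-g)^2\le g_h^2+g_hg+g^2\le\tfrac32(g_h^2+g^2).
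\]
Together with $g_h-g\le2\omega(h)$, this yields
\[
\frac14\int|g_h-g|^3\le\int|g_h^3-g^3|=2\int(g_h^3-g^3)_+\le12\,\omega(h)L^2 .
\]
\endproof

Thus an entropy solution is bounded after the initial time, and (\ref{ent}) holds there for every $\eta\in C^2$ which is convex on the range of $u$.

\begin{lemma}\label{diss}
Let $u$ be an entropy solution and $q_2'(u)=2uf'(u)$. Then
$\mu\doteq2uv-(u^2)_t-q_2(u)_x$ is a nonnegative measure, and
\begin{equation}\label{mu}
\mu(]s,t[\,\times\Omega)=\|u(s)\|^2-\|u(t)\|^2 .
\end{equation}
On any strip where $|u|\le M$, for every $\eta\in C^2$ and $q'=\eta'f'$,
\begin{equation}\label{dom}
\big|\eta(u)_t+q(u)_x-\eta'(u)v\big|\le\tfrac12\max_{[-M,M]}|\eta''|\cdot\mu .
\end{equation}
In particular, an entropy solution on $I=\R$ is reversible if and only if $\|u(t)\|$ is constant.
\end{lemma}

\proof The entropy $u^2$ gives $\mu\ge0$. Integrating and using $\langle u,\G[u]\rangle=0$, we get (\ref{mu}). For (\ref{dom}), apply (\ref{ent}) to the two functions $\frac12\max|\eta''|\,u^2\pm\eta(u)$, which are convex on $[-M,M]$. \endproof

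\section{Large time behavior of periodic solutions}

\subsection{Universal bounds}

\begin{lemma}\label{univ}
Every entropy solution on $[0,\infty[\,\times\T$ satisfies $\|u(t)\|_\infty\le C(1+1/t)$.
\end{lemma}

\proof Since $\|u(t)\|$ is nonincreasing, $S\doteq\sup_{t>0}\|u(t)\|/(1+1/t)$ is finite. Lemma \ref{ole} with $\tau=t/2$ gives
\[
\|u(t)\|_\infty\le C\big(1/t+\|u(t/2)\|^{1/2}\big)\le C\big(1+\sqrt S\big)(1+1/t).
\]
Hence $S\le C(1+\sqrt S)$, so that $S\le C$. \endproof

\begin{lemma}\label{reg}
If $U$ is a reversible solution on $\R\times\T$, then $U(t)$ satisfies (\ref{LL}) for every $t$.
\end{lemma}

\proof {\bf 1.} Lemma \ref{univ}, applied from arbitrarily early times, gives $|U|\le C$. Let $V=\G[U]$, and define
\[
M_U(h)\doteq\sup\big\{|D_kU(t,x)|:\ t\in\R,\ x\in\T,\ 0\le k\le h\big\},
\]
and $M_V(h)$ likewise. The reflection $(t,x)\mapsto(-t,-x)$ changes the sign of $D_hU$. Applying Lemma \ref{semi} to $U$ and to its reflection, and optimizing over $\tau>0$, we get
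\begin{equation}\label{two}
M_U(h)^2\le C\,h^2M_V(h).
\end{equation}

{\bf 2.} Let $\lambda_j\doteq\sup_t\lambda_j(U(t))$, in the notation of Lemma \ref{A1}. That lemma and (\ref{two}) give
\begin{equation}\label{rec}
\lambda_j^2\le C\,4^jM_V(2^{-j})\le C\Big(\sum_{i\le j}\lambda_i+\sum_{i>j}4^{j-i}\lambda_i\Big),\qquad j\ge0 .
\end{equation}
Since $M_U(h)\le Ch$, we also have $\lambda_j\le C2^j$. For $\ve\in\,]0,1]$ put $w_j=j+1+\ve2^j$. Then $S_\ve\doteq\sup_j\lambda_j/w_j$ is finite, and
\[
\sum_{i\le j}w_i+\sum_{i>j}4^{j-i}w_i\le C\big((j+1)^2+\ve2^j\big)\le Cw_j^2 .
\]
So (\ref{rec}) implies $S_\ve^2\le CS_\ve$, with $C$ independent of $\ve$. Letting $\ve\to0$ gives $\lambda_j\le C(j+1)$.
\medskip

{\bf 3.} The second inequality in (\ref{rec}) now gives $M_V(2^{-j})\le C4^{-j}(j+1)^2$. By (\ref{two}), $M_U(h)\le Ch^2\ln(2/h)$ for $h\le1$. Then (\ref{dyad}) yields $|U-m_h^\pm U|\le Ch\ln(2/h)$. Since $m_h^-U(x+h)=m_h^+U(x)$, this proves (\ref{LL}). \endproof

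\subsection{Proof of Theorem \ref{t1}}
Part (i) and the bounds (\ref{LL}) are Lemmas \ref{univ} and \ref{reg}.
\medskip

{\bf 1.} Let $s_n\to\infty$, and let $u_n$ be entropy solutions on $[-s_n-1,\infty[$ whose dissipation measures satisfy $\mu_n(]-s_n,s_n[\,\times\T)\to0$. We claim that a subsequence converges to a reversible solution in $L^\infty([-T,T]\times\T)$, for all $T$.

For $t\ge-s_n$, Lemma \ref{univ} and Lemma \ref{ole} with $\tau=1/2$ show that $|u_n|\le C$, and that (\ref{one})--(\ref{inf}) hold with $\omega(h)\le Ch^{1/4}$ for $h\le1$. By the Kolmogorov--Riesz theorem, all these $u_n(t)$ lie in one compact subset of $L^2(\T)$. By the equation, the maps $t\mapsto u_n(t)$ are uniformly Lipschitz in $H^{-1}$. They are therefore equicontinuous in $L^2$, and a subsequence converges to some $U$ in $C([-T,T];L^2)$ for all $T$.

The inequalities (\ref{ent}) pass to the limit, and $\|U(t)\|$ is constant by (\ref{mu}). Hence $U$ is reversible, and satisfies (\ref{LL}). Comparing $u_n$ and $U$ with their averages by means of (\ref{one}) and (\ref{LL}), we get
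\[
\|u_n(t)-U(t)\|_\infty\le h^{-1/2}\|u_n(t)-U(t)\|+Ch^{1/4},\qquad 0<h\le1 .
\]
Letting $n\to\infty$ and then $h\to0$ proves the claim.
\medskip

{\bf 2.} Applied to a sequence of reversible solutions, the claim shows that $\A$ is compact in $C(\T)$. Next, let $u$ be an entropy solution and $t_n\to\infty$. Since $\mu$ is a finite measure, the claim applies to $u_n=u(t_n+\cdot,\cdot)$ with $s_n=t_n/2$. This gives (ii).
\medskip

{\bf 3.} Fix $\ve>0$. Arguing by contradiction from the claim, we find an integer $n$ such that, for every entropy solution,
\[
t\ge n+1,\quad\mu(]t-n,t+n[\,\times\T)\le1/n\qquad\Longrightarrow\qquad\dist_{L^\infty}(u(t),\A)\le\ve .
\]
By (i) and (\ref{mu}), $\mu(]1,\infty[\,\times\T)\le C$. By Fubini's theorem and Chebyshev's inequality, the set in (iii) has measure at most $n+1+2Cn^2$. \endproof

\begin{remark}
The same estimates give existence on $\T$, for every $\bar u\in L^2$. Replace $\G$ by its truncation to the frequencies $|n|\le n_0$, and $\bar u$ by bounded approximations. Kru\v zkov's theorem and Picard iteration provide global solutions, for which Section 3 holds uniformly in $n_0$. As in step 1, a subsequence converges in $C(]0,\infty[;L^2)$. Continuity at $t=0$ follows from weak continuity and $\|u(t)\|\le\|\bar u\|$.
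\end{remark}

\subsection{Proof of Theorem \ref{t2}}
{\bf 1.} Let $L=\|\bar u\|$. Since ${\bf B}$ is symmetric, maps $L^2$ into $H^1$, and $v=-\partial_x{\bf B}u$, for $t>0$ we have
\[
\frac d{dt}N(u)=\big\langle{\bf B}u,\,v-f(u)_x\big\rangle=-\int f(u)\,v\,dx .
\]
By (\ref{inf}), the right side is bounded by $C\|u\|_\infty L^2\le CL^{8/3}(1+t^{-1/3})$. This proves the first part of (\ref{action}) for $t\le1$.

For $t\ge1$ we have $|u|\le CL^{2/3}$. Let $F'=f$ with $F(0)=0$, so that $|F''(u)|\le CL^{2/3}$. Integrating (\ref{dom}) with $\eta=F$, and using (\ref{mu}), we get
\[
\bigg|\Big[N(u)+\int F(u)\,dx\Big]_1^t\bigg|\le CL^{2/3}\,\mu(]1,t[\,\times\T)\le CL^{8/3}.
\]
Moreover $\int|F(u)|\le C\|u\|_\infty L^2\le CL^{8/3}$. This gives the first part of (\ref{action}) for all $t$. The second part follows because $|N(g)|\le C\|g\|^2$ on $\T$.
\medskip

{\bf 2.} By Theorem \ref{t1}, it is enough to prove (\ref{43}) for a reversible solution $U$ of (\ref{BH}). Let $V=HU$ and $\Lambda=\partial_xH$. By (\ref{LL}), $V$ and the powers of $U$ are bounded and continuous in time with values in $H^{1/2}(\T)$. The equations
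\[
(U^2)_t=-\tfrac23(U^3)_x+2UV,\qquad V_t=-U-\tfrac12\Lambda(U^2)
\]
therefore hold in $C(\R;H^{-1/2})$, and
\[
\frac d{dt}\int U^2V=\tfrac23\langle U^3,\Lambda U\rangle-\tfrac12\langle U^2,\Lambda(U^2)\rangle+\int(2UV^2-U^3).
\]
Since $U+iV$ has only positive frequencies, $\int(U+iV)^3=0$, and so $\int U^3=3\int UV^2$. We also use the formula
\[
\langle g,\Lambda\tilde g\rangle=\frac1{8\pi}\iint\frac{(g(x)-g(y))(\tilde g(x)-\tilde g(y))}{\sin^2\frac{x-y}2}\,dx\,dy
\]
and the identity $\frac23(\alpha^3-\beta^3)(\alpha-\beta)-\frac12(\alpha^2-\beta^2)^2=\frac16(\alpha-\beta)^4$. Writing $M_p=\frac1{2\pi}\int U^p$, we obtain
\[
\frac d{dt}\int U^2V\ge\frac1{48\pi}\iint\big(U(x)-U(y)\big)^4-\frac13\int U^3=\frac\pi6\big(M_4+3M_2^2-4M_3\big).
\]
Since $4M_3\le M_4+4M_2$, the right side is at least $\frac\pi6M_2(3M_2-4)$. But $M_2$ is constant in time and $\int U^2V$ is bounded. Hence $M_2\le4/3$. \endproof

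\section{Local decay on the line}

Let $u$ be as in Theorem \ref{t3}, and $v=Hu$. Lemma \ref{ole} with $\tau=L=1$ shows that, for $t\ge1$ and $0<h\le2$,
\begin{equation}\label{base}
\|u(t)\|_\infty\le C,\qquad \omega(h)\le Ch^{1/4},\qquad\|u(t,\cdot+h)-u(t,\cdot)\|_3\le Ch^{1/12}.
\end{equation}

\subsection{The monotonicity formula}
Fix an even Schwartz function $\chi\ge0$ with $\int\chi=1$, such that $\chi>0$ on $[-1,1]$ and $\widehat\chi$ is supported in $[-1,1]$. For instance, take a multiple of $\theta^2$, where $\widehat\theta\ge0$ is smooth, even, and supported in $[-\frac12,\frac12]$. For $R\ge1$ and $x_0\in\R$, set
\begin{equation}\label{weights}
a(x)=\frac1R\,\chi\Big(\frac{x-x_0}R\Big),\qquad\zeta(x)=\int_{-\infty}^xa(y)\,dy .
\end{equation}
For $0<\ell\le1$, let $H_\ell$ be the convolution with $\mathrm{sign}(x)/(\pi\max\{|x|,\ell\})$. These operators are bounded on $L^2$ uniformly in $\ell$, since they differ from the truncated Hilbert transforms by kernels of $L^1$ norm $2/\pi$. The truncation is chosen so that
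\begin{equation}\label{Lam}
\Lambda_\ell g(x)\doteq\partial_xH_\ell g(x)=\frac1\pi\int_{|x-y|>\ell}\frac{g(x)-g(y)}{(x-y)^2}\,dy
\end{equation}
has a kernel of one sign. By (\ref{base}), for $t\ge1$,
\begin{equation}\label{Hl}
\|H_\ell u\|_\infty\le C\ln\frac2\ell,\qquad
\|(H-H_\ell)u\|_3\le\frac1\pi\int_0^\ell\|u(\cdot+2h)-u\|_3\frac{dh}h\le C\ell^{1/12}.
\end{equation}
We take $\ell=R^{-6}$ and define
\[
J(t)=\int\zeta\,\frac{u^2+v^2}2\,dx,\qquad W(t)=\int a\,u^2H_\ell u\,dx,\qquad
Q(t)=\iint_{|x-y|>\ell}a(x)\frac{(u(x)-u(y))^4}{(x-y)^2}\,dx\,dy .
\]
Note that $0\le J\le1$, and $|W|\le C/R$ for $t\ge1$.

\begin{lemma}\label{mono}
For $1\le s<t$, with $\Sigma=\,]s,t[\,\times\R$, one has
\begin{gather}
J(t)-J(s)=\frac23\iint_\Sigma a\,u^3-\int_\Sigma\zeta\,d\mu+\O\big((t-s)R^{-3/2}\big),\label{J}\\
\frac1{6\pi}\int_s^tQ\,d\tau\le J(t)-J(s)+C\Big(\mu(\Sigma)+\frac1R+\frac{t-s}{R^{3/2}}\Big).\label{MF}
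\end{gather}
\end{lemma}

\proof We use the two equations
\begin{equation}\label{eqs}
u_t=v-\tfrac12(u^2)_x,\qquad (u^2)_t+\tfrac23(u^3)_x=2uv-\mu .
\end{equation}

{\bf 1.} Let ${\bf T}=-H\zeta H-\zeta$, so that $J=\int\zeta u^2+\frac12\langle u,{\bf T}u\rangle$. Testing the second equation in (\ref{eqs}) with $\zeta$ gives
\[
\Big[\int\zeta u^2\Big]_s^t=\iint_\Sigma\Big(\frac23a\,u^3+2\zeta uv\Big)-\int_\Sigma\zeta\,d\mu .
\]
By Lemma \ref{A2}(i), ${\bf T}$ is symmetric and acts only on frequencies $|\xi|\le1/R$. The first equation in (\ref{eqs}) then gives
\[
\frac d{dt}\,\frac12\langle u,{\bf T}u\rangle=\langle{\bf T}u,Hu\rangle+\frac12\int u^2\,\partial_x{\bf T}u=-2\int\zeta uv+\O(R^{-3/2}).
\]
Adding the two identities, we get (\ref{J}).
\medskip

{\bf 2.} The function $H_\ell u$ is Lipschitz on $\Sigma$, with
\[
(H_\ell u)_x=\Lambda_\ell u,\qquad (H_\ell u)_t=H_\ell v-\tfrac12\Lambda_\ell(u^2).
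\]
So we may test the second equation in (\ref{eqs}) with $aH_\ell u$. This gives
\[
W(t)-W(s)=\int_s^t(I_1+I_2+I_3)\,d\tau-\int_\Sigma aH_\ell u\,d\mu ,
\]
where
\[
I_1=\int a\Big(\frac23u^3\Lambda_\ell u-\frac12u^2\Lambda_\ell(u^2)\Big),\qquad
I_2=\int a\big(2uvH_\ell u+u^2H_\ell v\big),\qquad I_3=\frac23\int a'u^3H_\ell u .
\]
Here $I_3=\O(R^{-2})$, and Lemma \ref{A2}(iii) gives $I_1=\frac1{12\pi}Q+\O(R^{-2})$.

In $I_2$ we replace $H_\ell u$ by $v$, and $H_\ell v=HH_\ell u$ by $Hv=-u$. Since $H$ is bounded on $L^3$, (\ref{Hl}) shows that the error is $\O(R^{-1}\ell^{1/12})=\O(R^{-3/2})$. By Lemma \ref{A2}(ii),
\[
I_2=\int a(2uv^2-u^3)+\O(R^{-3/2})=-\frac13\int a\,u^3+\O(R^{-3/2}).
\]

{\bf 3.} In the sum $J+2W$ the terms $\int au^3$ cancel, and we are left with
\[
\big[J+2W\big]_s^t=\frac1{6\pi}\int_s^tQ\,d\tau-\int_\Sigma(\zeta+2aH_\ell u)\,d\mu+\O\big((t-s)R^{-3/2}\big).
\]
By (\ref{Hl}), $|aH_\ell u|\le CR^{-1}\ln(2R^6)\le C$. Since $|W|\le C/R$, this proves (\ref{MF}). \endproof

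\subsection{Proof of Theorem \ref{t3}}
{\bf 1.} Fix $t\ge1$ and a point $x$ with $0<\alpha\doteq|u(t,x)|\le C$. The set where $|u(t,\cdot)|>\alpha/2$ has measure at most $4/\alpha^2$. Hence
\[
\int_{y>x+1}\frac{(u(x)-u(y))^4}{(x-y)^2}\,dy\ge\frac{\alpha^4}{16}\int_{1+4/\alpha^2}^\infty\frac{dh}{h^2}\ge c_0\alpha^6 .
\]
It follows that $Q\ge c_0R^{-1}\int_{x_0-R}^{x_0+R}u^6$. Since $J\le1$ and $\mu$ has mass at most one, (\ref{MF}) bounds the left side of (\ref{Mor}) by $C(R+TR^{-1/2})$. Replacing $R$ with $\max\{R,T^{2/3}\}$, we get (i).
\medskip

{\bf 2.} Fix $s\ge1$. For large $t$, apply (\ref{MF}) with
\[
R=\big(t^{2/3}r(t)\big)^{1/2},\qquad x_0=-r(t)/2 .
\]
As $t\to\infty$ we have $tR^{-3/2}\to0$ and $x_0/R\to-\infty$. Thus $\zeta\to1$ pointwise, and $J(s)\to\|u(s)\|^2$. On the other hand, $\zeta\le1/2$ for $x\le-r(t)$, so that
\[
J(t)=\|u(t)\|^2-\int(1-\zeta)\frac{u^2+v^2}2\le\|u(s)\|^2-\frac14\int_{-\infty}^{-r(t)}u^2(t,x)\,dx .
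\]
Since $Q\ge0$, we conclude that
\[
\limsup_{t\to\infty}\int_{-\infty}^{-r(t)}u^2(t,x)\,dx\le C\,\mu(]s,\infty[\,\times\R).
\]
Letting $s\to\infty$ proves (ii).
\medskip

{\bf 3.} By (\ref{one}) and (\ref{base}), for every interval $E$, $p\ge1$, $t\ge1$ and $0<h\le1$,
\begin{equation}\label{loc}
\|u(t)\|_{L^\infty(E)}\le Ch^{1/4}+h^{-1/p}\|u(t)\|_{L^p(E+[-1,1])} .
\end{equation}
Let $\ve>0$. By (ii) and (\ref{loc}) with $p=2$, the supremum of $|u(t)|$ over $x\le-\ve t$ tends to zero. By (i), H\"older's inequality, and (\ref{loc}) with $p=6$,
\[
\limsup_{T\to\infty}\frac1T\int_1^T\|u(t)\|_{L^\infty([-\ve T,\ve T])}\,dt\le C\big(h^{1/4}+h^{-1/6}\ve^{1/6}\big).
\]
Since $r(t)\le\ve t$ for large $t$, the same quantity bounds the upper limit in (iii). Letting $\ve\to0$ and then $h\to0$ proves (iii).
\medskip

{\bf 4.} If $u$ is periodic in time and nonzero, then for a suitable $R$ the left side of (\ref{Mor}) grows linearly in $T$. This is impossible. If $u=\vp(x-ct)$ with $c\le0$, then $\vp=0$ by (i) when $c=0$, and by (ii) when $c<0$.

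Assume now $c>0$. Since $\|u(t)\|$ is constant, $\mu=0$ and $u$ is reversible. Applying (\ref{one}) to $u(t,x)$ and to $u(-t,-x)$, we see that $\vp$ is H\"older continuous. Hence it vanishes at infinity. Multiply (\ref{J}) by $R$, with $x_0=0$, $s=1$, $t=2$, and let $R\to\infty$. This gives
\begin{equation}\label{Poh}
c\int\vp^2=\frac23\int\vp^3 .
\end{equation}

We claim that $\vp\le c$. The equation reads $\big((\vp-c)^2\big)'=2H\vp$, and $(\vp-c)^2$ vanishes at the endpoints of each component of the bounded open set $\{\vp>c\}$. Therefore $Z\doteq(\vp-c)_+^2$ belongs to $H^1(\R)$, with $Z'=2H\vp$ on $\{\vp>c\}$ and $Z'=0$ a.e.\ elsewhere. Since $Z$ is a nondecreasing function of $\vp$, (\ref{Lam}) gives, for every $\ell\in\,]0,1]$,
\[
-\int Z'H_\ell\vp=\int Z\,\Lambda_\ell\vp=\frac1{2\pi}\iint_{|x-y|>\ell}\frac{(Z(x)-Z(y))(\vp(x)-\vp(y))}{(x-y)^2}\,dx\,dy\ge0 .
\]
As $\ell\to0$, the left side tends to $-\frac12\int(Z')^2$. Hence $Z\equiv0$, as claimed.

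Now (\ref{Poh}) gives $c\int\vp^2\le\frac23c\int\vp^2$, so $\vp=0$. \endproof

\appendix
\section{Estimates on the nonlocal source}

Let $\psi$ be an even Schwartz function such that $\widehat\psi$ is supported in $\{\frac12\le|\xi|\le2\}$ and $\sum_{j\ge0}\widehat\psi(2^{-j}\xi)=1$ for $|\xi|\ge1$. Let $\Delta_j$ be the convolution with $\psi_j=2^j\psi(2^j\cdot)$.

\begin{lemma}\label{A1}
Let $g\in L^\infty(\T)$ have zero mean, and let $\Phi$ be its primitive with zero mean. Set
\[
\lambda_j(g)=4^j\|\Delta_j\Phi\|_\infty,\qquad M_g(h)=\sup_{0\le k\le h}\|D_kg\|_\infty .
\]
Then, for all $j\ge0$,
\[
\lambda_j(g)\le C\,4^jM_g(2^{-j}),\qquad 4^jM_{\G[g]}(2^{-j})\le C\sum_{i\ge0}\min\{1,4^{j-i}\}\,\lambda_i(g).
\]
\end{lemma}

\proof {\bf 1.} We have $D_hg(x)=\Phi(x+h)+\Phi(x-h)-2\Phi(x)$. For an integer $n\ge1$,
\[
D_{nh}g(x)=\sum_{|i|<n}(n-|i|)\,D_hg(x+ih),
\]
so $M_g(|y|)\le(1+2^j|y|)^2M_g(2^{-j})$. Since $\psi$ is even and has zero integral,
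\[
\Delta_j\Phi(x)=\frac12\int_\R\psi_j(y)\,D_{|y|}g(x)\,dy .
\]
The first bound follows.
\medskip

{\bf 2.} Let $\tilde\psi$ be a Schwartz function with zero integral whose Fourier transform equals one on the support of $\widehat\psi$. The function $\G[\tilde\psi]$ is bounded, because $K$ is odd. It is $\O(|x|^{-2})$ at infinity, by the bound on $K'$ and because $\int\tilde\psi=0$. Condition {\bf(H2)} is invariant under $K\mapsto\lambda K(\lambda\,\cdot)$. Hence the functions $\G[2^i\tilde\psi(2^i\cdot)]$ are bounded in $L^1(\R)$ uniformly in $i$, and
\[
\|\Delta_i\G[\Phi]\|_\infty\le C\|\Delta_i\Phi\|_\infty=C\,4^{-i}\lambda_i(g).
\]
By Bernstein's inequality, a second difference of $\Delta_i\G[\Phi]$ with step at most $2^{-j}$ is bounded by $C\min\{1,4^{i-j}\}4^{-i}\lambda_i(g)$. Since $\G[\Phi]$ is a primitive of $\G[g]$, summing over $i$ gives the second bound. \endproof

\begin{lemma}\label{A2}
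Let $a,\zeta$ be as in (\ref{weights}), and let $\Pi$ be the projection on the frequencies $|\xi|\le1/R$. Let $u$ be a real function on $\R$ with $\|u\|\le1$ and $\|u\|_\infty\le C$, and let $v=Hu$.
\begin{itemize}
\item[(i)] The symmetric operator ${\bf T}=-H\zeta H-\zeta$ satisfies ${\bf T}=\Pi{\bf T}\Pi$ and $\|\partial_x{\bf T}u\|_\infty\le CR^{-3/2}$.
\item[(ii)] $\displaystyle\int a\,(u^3-3uv^2)=\O(R^{-3/2})$.
\item[(iii)] Uniformly in $\ell\in\,]0,1]$,
\[
\int a\Big(\frac23u^3\Lambda_\ell u-\frac12u^2\Lambda_\ell(u^2)\Big)=\frac1{12\pi}\iint_{|x-y|>\ell}a(x)\frac{(u(x)-u(y))^4}{(x-y)^2}\,dx\,dy+\O(R^{-2}).
\]
\end{itemize}
\end{lemma}

\proof {\bf 1.} One has ${\bf T}=H(H\zeta-\zeta H)$, and $\zeta$ has spectrum in $[-1/R,1/R]$. If $g$ has spectrum in $\{\pm\xi\ge1/R\}$, then $\zeta g$ has spectrum in $\{\pm\xi\ge0\}$, and so $H(\zeta g)=\zeta Hg$. Thus ${\bf T}={\bf T}\Pi$, and by symmetry ${\bf T}=\Pi{\bf T}\Pi$. Since $\|{\bf T}u\|\le2$, Bernstein's inequality gives (i).
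\medskip

{\bf 2.} The function $g=u+iv$ lies in $L^2\cap L^3$ and has spectrum in $[0,\infty[$. Hence $g^3-(\Pi g)^3$ is integrable, with spectrum in $[1/R,\infty[$, and its integral against $a$ vanishes. Therefore
\[
\Big|\int a\,g^3\Big|=\Big|\int a\,(\Pi g)^3\Big|\le\|a\|_\infty\|\Pi g\|_\infty\|g\|^2\le CR^{-3/2}.
\]
Taking the real part gives (ii).
\medskip

{\bf 3.} With $\rho(\alpha,\beta)=\frac1{12}\alpha^4-\frac13\alpha^3\beta$, one has the identity
\[
\tfrac23\alpha^3(\alpha-\beta)-\tfrac12\alpha^2(\alpha^2-\beta^2)=\tfrac1{12}(\alpha-\beta)^4+\rho(\alpha,\beta)-\rho(\beta,\alpha).
\]
Apply it with $\alpha=u(x)$, $\beta=u(y)$, use (\ref{Lam}), and exchange $x$ and $y$ in the last term. All integrals converge absolutely, since $\ell>0$. The remainder in (iii) equals
\[
\int\Big(\frac{u^4}{12}\,{\cal C}[1]-\frac{u^3}3\,{\cal C}[u]\Big)dx,\qquad
{\cal C}[g](x)\doteq\frac1\pi\int_{|x-y|>\ell}\frac{a(x)-a(y)}{(x-y)^2}\,g(y)\,dy .
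\]
By Taylor's formula,
\[
\left|\frac{a(x)-a(y)}{(x-y)^2}-\frac{a'(x)}{x-y}\,{\bf 1}_{\{|x-y|<R\}}\right|\le\frac C{R\,\big(R^2+(x-y)^2\big)} .
\]
The right side is a convolution kernel of $L^1$ norm $\O(R^{-2})$. The truncated kernel $1/(x-y)$ annihilates constants and is uniformly bounded on $L^2$, while $|a'|\le CR^{-2}$. Hence $\|{\cal C}[1]\|_\infty+\|{\cal C}[u]\|\le CR^{-2}$, and (iii) follows. \endproof

\begin{thebibliography}{99}
\bibitem{AIT} T. Alazard, M. Ifrim and D. Tataru, A Morawetz inequality for water waves, {\it Amer. J. Math.} {\bf 144} (2022).
\bibitem{BiH} J. Biello and J. K. Hunter, Nonlinear Hamiltonian waves with constant frequency and surface waves on vorticity discontinuities, {\it Comm. Pure Appl. Math.} {\bf 63} (2010).
\bibitem{BFNS} L. Bociu, E. Ftaka, K. T. Nguyen and J. Schino, Piecewise regular solutions to scalar balance laws with singular nonlocal sources, arXiv:2409.01703.
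\bibitem{BGGN} A. Bressan, S. T. Galtung, K. Grunert and K. T. Nguyen, Shock interactions for the Burgers--Hilbert equation, {\it Comm. Partial Differential Equations} {\bf 47} (2022).
\bibitem{BN} A. Bressan and K. T. Nguyen, Global existence of weak solutions for the Burgers--Hilbert equation, {\it SIAM J. Math. Anal.} {\bf 46} (2014).
\bibitem{BZ} A. Bressan and T. Zhang, Piecewise smooth solutions to the Burgers--Hilbert equation, {\it Commun. Math. Sci.} {\bf 15} (2017).
\bibitem{CS} P. Cannarsa and C. Sinestrari, {\it Semiconcave Functions, Hamilton--Jacobi Equations, and Optimal Control}, Birkh\"auser, 2004.
\bibitem{CCG} \'A. Castro, D. C\'ordoba and F. Gancedo, Singularity formations for a surface wave model, {\it Nonlinearity} {\bf 23} (2010).
\bibitem{CCZ} \'A. Castro, D. C\'ordoba and F. Zheng, Stability of traveling waves for the Burgers--Hilbert equation, {\it Anal. PDE} {\bf 16} (2023).
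\bibitem{CGP} \'A. Castro, J. G\'omez-Serrano and M. M. G. Pascual-Caballo, Linear instability of a Burgers--Hilbert traveling wave, arXiv:2605.03920.
\bibitem{D} C. M. Dafermos, Continuous solutions for balance laws, {\it Ric. Mat.} {\bf 55} (2006).
\bibitem{DG} J. Dahne and J. G\'omez-Serrano, Highest cusped waves for the Burgers--Hilbert equation, {\it Arch. Ration. Mech. Anal.} {\bf 247} (2023).
\bibitem{DN} N. De Nitti, Uniqueness of entropy solutions to the Burgers--Hilbert equation, preprint, cvgmt.sns.it, paper 7943.
\bibitem{FN} E. Ftaka and K. T. Nguyen, On scalar nonlinear balance laws with singular nonlocal sources, arXiv:2605.17422.
\bibitem{GJO} M. Goldman, M. Josien and F. Otto, New bounds for the inhomogenous Burgers and the Kuramoto--Sivashinsky equations, {\it Comm. Partial Differential Equations} {\bf 40} (2015).
\bibitem{H} J. K. Hunter, The Burgers--Hilbert equation, in {\it Theory, Numerics and Applications of Hyperbolic Problems II}, Springer, 2018.
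\bibitem{HI} J. K. Hunter and M. Ifrim, Enhanced life span of smooth solutions of a Burgers--Hilbert equation, {\it SIAM J. Math. Anal.} {\bf 44} (2012).
\bibitem{HITW} J. K. Hunter, M. Ifrim, D. Tataru and T. K. Wong, Long time solutions for a Burgers--Hilbert equation via a modified energy method, {\it Proc. Amer. Math. Soc.} {\bf 143} (2015).
\bibitem{K} S. N. Kru\v zkov, First order quasilinear equations in several independent variables, {\it Mat. Sb.} {\bf 81} (1970).
\bibitem{MX} O. I. H. M\ae hlen and J. Xue, One-sided H\"older regularity of global weak solutions of negative order dispersive equations, arXiv:2107.01039.
\bibitem{MP} C. Mu\~noz and G. Ponce, Breathers and the dynamics of solutions in KdV type equations, {\it Comm. Math. Phys.} {\bf 367} (2019).
\bibitem{SW} J.-C. Saut and Y. Wang, The wave breaking for Whitham-type equations revisited, {\it SIAM J. Math. Anal.} {\bf 54} (2022).
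\bibitem{S} E. M. Stein, {\it Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.
\bibitem{T} L. Tartar, Compensated compactness and applications to partial differential equations, in {\it Nonlinear Analysis and Mechanics: Heriot--Watt Symposium IV}, Pitman, 1979.
\bibitem{Y} R. Yang, Shock formation of the Burgers--Hilbert equation, {\it SIAM J. Math. Anal.} {\bf 53} (2021).
\end{thebibliography}

\end{document}
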